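\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\bk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\bD}{\mathbf D}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bv}{\mathbf v}
\newcommand{\bF}{\mathbf F}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\re}{Re}
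\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{Exponentially many fully localised three-dimensional\\ solitary water waves at a fixed speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The three-dimensional gravity-capillary water-wave problem is known to have `fully localised' solitary waves, which decay in every horizontal direction, but the existing constructions supply only finitely many of them at any one speed. In this paper we consider water of large finite or infinite depth and fix any speed slightly below the minimum speed of linear waves. We show that there is a fully localised solitary wave for every finite binary word. The number of geometrically distinct waves therefore grows at least exponentially with their energy, and every bi-infinite word is realised by a steady wave. The waves are planar arrays of packets, bound by a balance between the overlap of their envelopes and the mean flow which they induce. The proof combines a reduction which is uniform in the number of packets with an exact conservation law.
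\end{abstract}

\section{Introduction}

\subsection{The hydrodynamic problem}

Irrotational gravity-capillary waves which travel with speed $c$ in the $x$-direction on water of depth $h\in(0,\infty]$ are described by the equations
\begin{alignat}{2}
\phi_{xx}+\phi_{yy}+\phi_{zz}&=0, &\qquad& -h<z<\eta(x,y),\label{ww1}\\
\phi_z&=0, && z=-h,\label{ww2}\\
\phi_z-\nabla\eta\cdot\nabla\phi+c\eta_x&=0, && z=\eta,\label{ww3}\\
-c\phi_x+\tfrac12|\nabla_3\phi|^2+\eta-\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}&=0, && z=\eta,\label{ww4}
\end{alignat}
where $\nabla=(\partial_x,\partial_y)$, $\nabla_3=(\nabla,\partial_z)$, and \eqref{ww2} is omitted if $h=\infty$. Lengths are measured in units of the capillary length, so that the Bond number is $\beta=h^{-2}$. A \emph{fully localised solitary wave} is a nontrivial smooth solution for which $\eta$ and $\nabla_3\phi$ vanish at infinity and the energy
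\[
\frac12\int_{-h<z<\eta}|\nabla_3\phi|^2+\int_{\R^2}\Big(\tfrac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)
\]
is finite. Two waves are \emph{geometrically distinct} if their profiles are not related by translations and reflections in the coordinate axes.

Fully localised solitary waves were constructed for $\beta>\frac13$ by Groves \& Sun (2008) and Buffoni, Groves, Sun \& Wahl\'en (2013), and for $0<\beta<\frac13$ by Buffoni, Groves \& Wahl\'en (2018). Buffoni, Groves \& Wahl\'en (2022) found two of them on deep water. None exist without surface tension (Lokharu \& Nilsson 2026).

It is natural to ask how many there are. For two-dimensional waves on water of finite depth, Buffoni, Groves \& Toland (1996) and Buffoni \& Groves (1999) found parameter regions at each point of which there are infinitely many solitary waves. In three dimensions, Ehrnstr\"om \& Groves (2026) recently showed that each nondegenerate symmetric lump of the KP-I equation generates a solitary wave of a model equation, the full-dispersion KP-I equation. The first lump has been continued to \eqref{ww1}--\eqref{ww4} by Gui, Lai, Liu, Wei \& Yang (2025), and the first two by Groves \& Wahl\'en (2025). In these results the admissible interval of speeds depends upon the lump, so that only finitely many waves are guaranteed at a given speed. Multi-lump waves have been computed for a deep-water model by Wang \& Vanden-Broeck (2015). Here we prove that the full three-dimensional problem has infinitely many fully localised solitary waves at fixed values of $h$ and $c$, and that they are as numerous as the homoclinic orbits in a Smale horseshoe.

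The minimum speed $c_0$ of linear waves is given by
\[
c_0^2=\min_{k>0}\frac{(1+k^2)\tanh hk}{k},
\]
and for large $h$ the minimum is attained at a single wave number $\omega\approx1$. Set
\[
c^2=c_0^2(1-\eps^2),\qquad \bx=(x,y),\qquad \bX=(X,Y)=\eps\bx .
\]
The Ansatz $\eta=\eps\re(\e^{\ii\omega x}\zeta(\bX))$ leads formally, as $\eps\to0$ and $h\to\infty$, to the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
A\zeta=\gamma|\zeta|^2\zeta,\qquad A=1-\tfrac12\partial_X^2-\partial_Y^2,\qquad\gamma=\tfrac{11}{16}.
\end{equation}
We write $|\bX|_*=(2X^2+Y^2)^{1/2}$. The following facts are classical (Gidas, Ni \& Nirenberg 1981; Weinstein 1985; Kwong 1989).

\begin{lemma}\label{ground state}
Equation \eqref{NLS} has a smooth positive solution $Q$ which depends only upon $r=|\bX|_*$ and has the following properties.
\begin{enumerate}
\item[(i)] Both $Q$ and $-\partial_rQ$ are asymptotic to the same positive multiple of $r^{-1/2}\e^{-r}$ as $r\to\infty$, and all derivatives of $Q$ are $O(\e^{-r})$.
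\item[(ii)] The solutions $\psi\in H^2(\R^2;\mathbb C)$ of $A\psi=\gamma Q^2(2\psi+\bar\psi)$ are the real linear combinations of $Q_1=Q_X$, $Q_2=Q_Y$ and $Q_3=\ii Q$.
\end{enumerate}
\end{lemma}

Our waves consist of a `spine' of packets of alternating sign which travel abreast. Some of them carry a pair of `ribs', one ahead and one behind (see Figure~\ref{sketch}). Define
\[
\mu=\eps+h^{-1},\qquad L=\log\frac1\mu,\qquad \bp_\pm(\xi)=\Big(\pm\sqrt{\tfrac12(1-\xi^2)},\,\xi\Big),
\]
so that $|\bp_\pm(\xi)|_*=1$. Given an integer $N_0\ge2$ and a word $\sigma\in\{0,1\}^n$, let $N=(n+1)N_0$, and call $j\in\{1,\dots,N\}$ \emph{ribbed} if $j=iN_0$ with $1\le i\le n$ and $\sigma_i=1$. A \emph{configuration of type $\sigma$} is a set $\Sigma=\Sigma_1\cup\dots\cup\Sigma_N$, where the row $\Sigma_j$ consists of the spine point $(0,Y_j)$ and, if $j$ is ribbed, the two ribs $(0,Y_j)+r_j\bp_\pm(\xi_j)$. We write $d_j=Y_{j+1}-Y_j$ and require that $Y_1=0$ and
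\begin{equation}\label{box}
d_j,\ r_j\in[L,L+4\log L],\qquad|\xi_j|\le\tfrac1{100}.
\end{equation}

\begin{figure}[h]
\[
\begin{array}{cccccccccccccccc}
&&&\oplus&&&&&&&&\oplus&&&&\\
\ominus&\oplus&\ominus&\oplus&\ominus&\oplus&\ominus&\oplus&\ominus&\oplus&\ominus&\oplus&\ominus&\oplus&\ominus&\oplus\\
&&&\oplus&&&&&&&&\oplus&&&&
\end{array}
\]
\caption{The packets for the word $101$, drawn with $N_0=4$. The wave travels up the page.}\label{sketch}
\end{figure}

\begin{theorem}\label{main}
There exist $\mu_0>0$, $C>0$ and $N_0\in\mathbb N$ with the following property. Suppose that $\eps>0$ and $h\in(0,\infty]$ satisfy $\eps+h^{-1}\le\mu_0$, and that $c^2=c_0^2(1-\eps^2)$. For every finite binary word $\sigma$ equations \eqref{ww1}--\eqref{ww4} have a fully localised solitary wave whose profile $\eta_\sigma$ is even in $x$ and satisfies
\begin{equation}\label{shape}
\sup_{\bx\in\R^2}\Big|\eta_\sigma(\bx)-\eps\cos\omega x\sum_j(-1)^j\sum_{\bX'\in\Sigma_j}Q(\eps\bx-\bX')\Big|\le\frac{C\eps}{L}
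\end{equation}
for some configuration of type $\sigma$.
\end{theorem}

The essential point is that $\mu_0$ does not depend upon the word.

\begin{corollary}\label{count}
Fix $h$ and $c$ as in Theorem~\ref{main}.
\begin{enumerate}
\item[(i)] There exists $\varkappa>0$ such that, for all large $E$, there are at least $\e^{\varkappa E}$ geometrically distinct fully localised solitary waves with speed $c$ and energy at most $E$.
\item[(ii)] For every $\sigma\in\{0,1\}^{\mathbb Z}$ there is a smooth solution of \eqref{ww1}--\eqref{ww4} which satisfies \eqref{shape}, with $j$ ranging over $\mathbb Z$, and whose profile tends to zero as $|x|\to\infty$ uniformly in $y$.
\end{enumerate}
\end{corollary}

These results cover all sufficiently small Bond numbers. Our argument does not apply to larger Bond numbers, and in particular it leaves the corresponding question for $\beta>\frac13$ open.

\subsection{The method}

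The waves in Theorem~\ref{main} are not obtained by perturbing a fixed solution of \eqref{NLS}. They owe their existence to a term which that equation neglects. A packet drives a mean flow, which adds the term
\[
\zeta\,M_{11}(\eps\bD)|\zeta|^2,\qquad M_{11}(\bk)=\frac{k_1^2}{|\bk|\tanh h|\bk|},\qquad\bD=-\ii\nabla,
\]
to the right-hand side of \eqref{NLS}. This term is familiar from the Davey--Stewartson equation and from the work of Dysthe (1979) and Hogan (1985); Akylas, Dias \& Grimshaw (1998) showed that the mean flow gives deep-water solitary waves algebraic tails. It has size $\mu$, and for two packets at distance $d$ it produces a force of size $\eps d^{-4}+h^{-1}d^{-3}$, which is attractive if they travel abreast and repulsive if one follows the other. The overlap of the envelopes produces a force of size $d^{-1/2}\e^{-d}$, which is repulsive for opposite signs and attractive for equal signs. With the signs in Figure~\ref{sketch} the two forces can balance on every bond when $d\approx L$.

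There are two obstacles to letting $N\to\infty$ with $\eps$ and $h$ fixed. The first is that Sobolev norms grow with $N$, while the Fourier multipliers in the problem are singular at the origin and need not be bounded on $L^\infty$. In Section~\ref{spaces} we introduce uniformly local spaces weighted by the distance to $\Sigma$, on which these multipliers lose only a logarithm. In Section~\ref{reduction} we carry out in these spaces a reduction of the kind used by Buffoni, Groves \& Wahl\'en (2022) and Ehrnstr\"om \& Groves (2026). In Section~\ref{projected} we solve the reduced equation up to three Lagrange multipliers for each packet, and compute the multipliers for the ribs.

The second obstacle is that the force carried by a bond of the spine is the sum of the forces on all packets to one side of it, so that errors made packet by packet would accumulate. In Section~\ref{flux} we instead compute this sum as the flux of transverse momentum through one vertical plane, using an exact conservation law for the water-wave problem. The resulting error is independent of $N$. In Section~\ref{balance} we make all the forces vanish by means of the Poincar\'e--Miranda theorem.

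Several of these ideas have precedents in elliptic theory. Lyapunov--Schmidt reductions which are uniform in the number of bumps were used by Lin, Ni \& Wei (2007), and chains of bumps of alternating sign by Musso, Pacard \& Wei (2012). Flux balancing is standard in gluing constructions for surfaces of constant mean curvature (Kapouleas 1990), and clusters sustained by a long-range nonlocal term were found for a Schr\"odinger--Poisson equation by Ruiz \& Vaira (2011).

\section{Function spaces}\label{spaces}

Throughout the paper $\mu$ is sufficiently small, and constants in the notation $\lesssim$ and $O(\cdot)$ are independent of $\eps$, $h$, $N_0$, $\sigma$ and the configuration $\Sigma$. We write
\[
\Lambda=\log\frac1\eps,\qquad\nu=\mu^{9/10},
\]
and note that $\eps\Lambda\le\mu L\lesssim\nu$ and $\eps\Lambda^l\lesssim\nu$ for each fixed $l$.

Let $w(\bX)=1+\dist(\bX,\Sigma)$. For $r,s\in\mathbb N_0$ and $\alpha\ge0$ we define a space $\XX^s_\alpha\subset H^s_{\rm loc}(\R^2)$ of functions of $\bx$ and a space $\YY^r_\alpha\subset C^r(\R^2)$ of functions of $\bX$ by the norms
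\[
|u|_{s,\alpha}=\sup_{\bx}w(\eps\bx)^\alpha\|u\|_{H^s(B_1(\bx))},\qquad
\|f\|_{r,\alpha}=\max_{j\le r}\sup_{\bX}w(\bX)^\alpha|\nabla^jf(\bX)|.
\]
The functions may take values in a Hilbert space. We abbreviate $\YY^r_{3/4}$ and its norm to $\YY^r$ and $\|\cdot\|_r$. Multiplication is bounded $\XX^s_\alpha\times\XX^s_{\alpha'}\to\XX^s_{\alpha+\alpha'}$ for $s\ge2$, and likewise for the spaces $\YY^r_\alpha$. If $u(\bx)=f(\eps\bx)$ has its spectrum in a fixed bounded set, then $|u|_{s,\alpha}$ and $\|f\|_{0,\alpha}$ are comparable for every $s$.

\begin{proposition}\label{mean}
For $0\le\alpha<1$ the mean value of $w^{-\alpha}$ over any disc $B_R(\bX)$ is $O((w(\bX)+R)^{-\alpha})$.
\end{proposition}
\begin{proof}
If $R\le\frac12w(\bX)$, then $w\ge\frac12w(\bX)$ on the disc. It therefore suffices to show that the mean is always $O(R^{-\alpha})$. This follows by integration over level sets once we know that
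\[
\big|\{\dist(\cdot,\Sigma)\le s\}\cap B_R(\bX)\big|\lesssim sR,\qquad 0<s\le R.
\]
For $s\ge L$ the set on the left lies in the strip $|X|\le2s$. For $s\le L$ it is covered by $O(1+R/L)$ discs of radius $s$.
\end{proof}

For a possibly operator-valued symbol $m$ we write $m\prec b$ if $|\nabla^jm(\bk)|\lesssim b(\bk)|\bk|^{-j}$ for $\bk\neq\mathbf 0$ and each $j\ge0$.

\begin{proposition}\label{mult}
Let $0\le\alpha'<\alpha<1$.
\begin{enumerate}
\item[(i)] If $m\prec(1+|\bk|)^l$ for an integer $l\le s$, then $|m(\bD)u|_{s-l,\alpha'}\lesssim\Lambda|u|_{s,\alpha}$.
\item[(ii)] Suppose that $m$ is supported in $|\bk|\le1$ and $m\prec(|\bk|+h^{-1})^l$. Then the norm of $m(\eps\bD)\colon\YY^1_\alpha\to\YY^0_{\alpha'}$ is $O(\mu^l)$ for $l=0,\frac12$, and $O(\mu L)$ for $l=1$.
\item[(iii)] Suppose that $m$ is supported in $|\bk|\le1$ and has bounded derivatives of all orders. Let $m_r$ be its Taylor polynomial of degree $r-1$ at the origin, with $m_0=0$. Then $\|(m-m_r)(\eps\bD)f\|_{0,\alpha}\lesssim\eps^r\|f\|_{r,\alpha}$. Here any $\alpha\ge0$ is allowed.
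\end{enumerate}
\end{proposition}
\begin{proof}
(i) A dyadic decomposition shows that the kernel of $m(\bD)$ and all its derivatives are $O(|\bx|^{-2})$ for $|\bx|\ge1$. To estimate $m(\bD)u$ on $B_1(\bx)$, split $u$ smoothly into a part supported in $B_3(\bx)$ and a part vanishing on $B_2(\bx)$. Plancherel's theorem applies to the first. By Proposition~\ref{mean} the second contributes at most a multiple of $|u|_{s,\alpha}$ times
\[
\int\frac{w(\eps\bx')^{-\alpha}\dd\bx'}{(1+|\bx-\bx'|)^2}\lesssim\sum_{i\ge0}\big(w(\eps\bx)+\eps2^i\big)^{-\alpha}\lesssim\Lambda\,w(\eps\bx)^{-\alpha'}.
\]

(ii) The dyadic piece of $m(\eps\bK)$ with $|\bK|\approx r$ has a kernel bounded by a multiple of $(\eps r+h^{-1})^lr^2(1+r|\bX|)^{-4}$. By Proposition~\ref{mean},
\[
r^2(1+r|\cdot|)^{-4}*w^{-\alpha}\lesssim(w+r^{-1})^{-\alpha}\le\min(1,r^{\alpha-\alpha'})\,w^{-\alpha'}.
\]
For $r\ge1$ we gain a factor $r^{-1}$ by writing the piece as an operator acting on $\nabla f$. The result follows by evaluating the dyadic sums
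\[
\sum_{r\le1}\mu^lr^{\alpha-\alpha'}+\sum_{1\le r\lesssim1/\eps}(\eps r+h^{-1})^lr^{-1}.
\]

(iii) The operator $m(\eps\bD)$ is convolution with a Schwartz function at scale $\eps$. Apply Taylor's theorem to $f$ and use $w(\bX)\le(1+|\bX-\bX'|)w(\bX')$.
\end{proof}

The truncations of a function in $\XX^s_\alpha$ converge to it in $\XX^s_{\alpha'}$. Identities between multipliers and products which hold for compactly supported functions therefore remain valid in these spaces.

We now introduce the symbols which we need. Let $\HH=L^2(-h,0)^3$, and let $P(\bk)$ be the orthogonal projection of $\HH$ onto $\{(\ii\bk\Phi,\Phi'):\Phi\in H^1(-h,0)\}$. Fix a smooth function $\chi(z)$ with $\chi(0)=1$ which vanishes for $z\le-1$, and define
\[
R(\bk)=P(\bk)(\chi',0,-\ii k_1\chi),\qquad G_0(\bk)=|\bk|\tanh h|\bk|,\qquad M(\bk)=\frac{\bk\otimes\bk}{G_0(\bk)} .
\]

\begin{proposition}\label{symbols}
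One has $P\prec1$, $R\prec(|\bk|+h^{-1})^{1/2}$ and $M\prec|\bk|+h^{-1}$. Furthermore $|R|_\HH^2=M_{11}$,
\begin{equation}\label{R}
R(\bk)=(\ii\bk\Phi,\Phi')\quad\text{with}\quad\Phi=-\frac{\ii k_1\cosh|\bk|(z+h)}{|\bk|\sinh|\bk|h},
\end{equation}
and for each $b\in H^1(-h,0)$ which vanishes for $z\le-1$,
\begin{equation}\label{trace}
P(\bk)(b',0,-\ii k_1b)=b(0)R(\bk).
\end{equation}
\end{proposition}
\begin{proof}
We have $P(\bk)V=(\ii\bk\Phi,\Phi')$, where
\begin{equation}\label{weak}
\int_{-h}^0\big(\bk\cdot\bk\,\Phi f+\Phi'f'\big)\dd z=\int_{-h}^0\big(-\ii(k_1V_1+k_2V_2)f+V_3f'\big)\dd z
\end{equation}
for all $f\in H^1(-h,0)$. For $V=(b',0,-\ii k_1b)$ the right-hand side is $-\ii k_1b(0)f(0)$, which gives the identities.

Fix a real $\bk_0\ne\mathbf0$ and give $H^1(-h,0)$ the norm $(|\bk_0|^2\|f\|^2+\|f'\|^2)^{1/2}$. The left-hand side of \eqref{weak} is uniformly coercive for complex $\bk$ with $|\bk-\bk_0|\le\frac1{10}|\bk_0|$, and the functional $f\mapsto f(0)$ has norm $G_0(\bk_0)^{-1/2}$. Also $1/G_0(\bk)=\Phi(0)$ when the right-hand side is replaced by $f(0)$. Hence $P$, $R$ and $1/G_0$ are holomorphic in this ball, and are bounded there by multiples of $1$, $|\bk_0|G_0(\bk_0)^{-1/2}$ and $1/G_0(\bk_0)$ respectively. Cauchy's estimates and the inequality $k\coth hk\le k+h^{-1}$ complete the proof.
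\end{proof}

The linearised problem has the symbol
\[
g(\bk)=1+|\bk|^2-c^2M_{11}(\bk).
\]
Fix smooth real radial functions $\kappa$, $\tilde\kappa$, supported in $|\bk|\le\frac1{10}$, such that $\kappa=1$ near the origin and $\tilde\kappa=1$ near the support of $\kappa$. Define
\[
T(\bk)=\frac{1-\kappa(\bk-\omega\be_1)-\kappa(\bk+\omega\be_1)}{g(\bk)},\qquad
J_\eps=\frac{2\eps^2\kappa(\eps\bD)}{g(\omega\be_1+\eps\bD)} .
\]

\begin{proposition}\label{inverse}
One has $\omega=1+O(h^{-2})$, $c_0^2=2+O(h^{-2})$ and $T\prec(1+|\bk|)^{-2}$. The $j$th derivatives of the symbol of $J_\eps-A^{-1}$ are $O(\min(1,\mu\langle\bK\rangle)\langle\bK\rangle^{-2-j})$, and
\[
\|(J_\eps-A^{-1})f\|_1\lesssim\nu\|f\|_0,\qquad\|A^{-1}f\|_1\lesssim\|f\|_0 .
\]
\end{proposition}
\begin{proof}
On $[\frac12,2]$ the function $\mathsf c(k)=(1+k^2)k^{-1}\tanh hk$ differs from $k+k^{-1}$ by an amount which is exponentially small in $h$, together with its derivatives. Elsewhere $\mathsf c(k)\ge(1+k^2)/(k+h^{-1})\ge\frac94$. This gives the estimates for $\omega$ and $c_0$, and shows that $1-c_0^2/\mathsf c(k)\gtrsim\min(1,(k-\omega)^2)$. Thus
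\[
\frac{g(\bk)}{1+|\bk|^2}=1-(1-\eps^2)\,\frac{c_0^2}{\mathsf c(|\bk|)}\,\frac{k_1^2}{|\bk|^2}\gtrsim\min\Big(1,\ \eps^2+\min_\pm|\bk\mp\omega\be_1|^2\Big),
\]
because each of the three factors lies in $[0,1]$. The bound for $T$ follows from this estimate and Proposition~\ref{symbols}.

Next write $g=g_0+\eps^2c_0^2M_{11}$. The function $g_0$ vanishes with its gradient at $\omega\be_1$, and near this point it is exponentially close to $(|\bk|-1)^2+2k_2^2/|\bk|$. By Taylor's theorem the $j$th derivatives of
\[
\eps^{-2}g(\omega\be_1+\eps\bK)-(2+K_1^2+2K_2^2)
\]
are $O((h^{-1}+\eps\langle\bK\rangle)\langle\bK\rangle^{2-j})$ for $\eps|\bK|\le\frac1{10}$. Together with the lower bound for $g$ this gives the symbol estimate. In an inhomogeneous dyadic decomposition the piece of $J_\eps-A^{-1}$ with $\langle\bK\rangle\approx r$ therefore has norm $O(\min(1,\mu r)/r)$ from $\YY^0$ to $\YY^1$, and these norms sum to $O(\mu L)$. The same argument applies to $A^{-1}$.
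\end{proof}

\section{Reduction}\label{reduction}

We flatten the fluid domain by writing $c\,\Phi(\bx,z)=\phi(\bx,z+\chi(z)\eta(\bx))$, and regard $V=\nabla_3\Phi$ as a function of $\bx$ with values in $\HH$. After the null Lagrangian $-c^2\Phi_x$ is discarded, the variational principle of Luke (1967) has the density
\[
\ell(\eta,\nabla\eta,V)=\tfrac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1+c^2\Big(\tfrac12\big((I+B(\eta))V,V\big)_\HH-(F\eta,V)_\HH\Big),
\]
where
\[
F\eta=(\chi'\eta,0,-\chi\eta_x),\qquad
I+B(\eta)=\begin{pmatrix}(1+\chi'\eta)I_2&-\chi\nabla\eta\\[1mm]-\chi\nabla\eta^{\rm T}&\dfrac{1+\chi^2|\nabla\eta|^2}{1+\chi'\eta}\end{pmatrix}.
\]
The function $\ell$ is analytic near the origin of $\R^3\times\HH$, uniformly in $h$. Its Euler--Lagrange equations are
\begin{gather}
V=P(\bD)\big(F\eta-B(\eta)V\big),\label{V eqn}\\
\EE(\eta):=\ell_\eta-\nabla\cdot\ell_{\nabla\eta}=0.\label{eta eqn}
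\end{gather}
We call a map on a ball \emph{boundedly analytic} if it extends to a holomorphic map of size $O(1)$ on the corresponding complex ball.

\begin{lemma}\label{analytic}
There exists $c_1>0$ such that \eqref{V eqn} has a unique solution $V(\eta)\in\XX^3_{2/3}$ whenever $|\eta|_{4,3/4}<c_1/\Lambda$. With this choice of $V$ one has
\[
\EE(\eta)=g(\bD)\eta+\NN(\eta),
\]
where $\NN$ vanishes to second order at the origin. The maps $V$ and $\NN$ are boundedly analytic on this ball, with values in $\XX^3_{2/3}$ and $\XX^2_{7/8}$ respectively.

Every nontrivial zero of $\EE$ in the ball is the profile of a fully localised solitary wave with energy at most $C(\eps)N$.
\end{lemma}
\begin{proof}
By Proposition~\ref{mult}(i) the operator $P(\bD)B(\eta)$ has norm $O(\Lambda|\eta|_{4,3/4})$ on $\XX^3_{2/3}$. Equation \eqref{V eqn} is therefore solved by a Neumann series, whose first term is $R(\bD)\eta$.

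The part of $\EE$ which is linear in $(\eta,V)$ is $\eta-\Delta\eta-c^2F^*V$, and $F^*P(\bD)F=M_{11}(\bD)$. Thus $\NN$ is the sum of $c^2F^*P(\bD)(BV)$ and local terms which are at least quadratic in $(\eta,V)$. Since $BV$ is bounded in $\XX^3_{4/3}$ and the local terms are bounded in $\XX^2_{4/3}$, the assertion about $\NN$ follows from Proposition~\ref{mult}(i).

Because $\int w^{-8/3}\dd\bX\lesssim N$, the space $\XX^s_{4/3}$ is embedded in $H^s(\R^2)$ with norm $O(\eps^{-1}N^{1/2})$. If $\EE(\eta)=0$, then $\eta=-g(\bD)^{-1}\NN(\eta)$, and so
\[
\|\eta\|_{H^4}+\|V\|_{H^3}\le C(\eps)N^{1/2}.
\]
By \eqref{V eqn}, $V$ is a gradient $\nabla_3\Phi$, and the corresponding function $\phi$ is a weak solution of \eqref{ww1}--\eqref{ww3}. Since $\eta\in C^{2,1/2}$, local Schauder estimates show that $\phi$ is of class $C^{2,1/2}$ up to the boundary and that $\nabla_3\phi$ vanishes at infinity. Equation \eqref{eta eqn} then gives \eqref{ww4} by Luke's principle. Smoothness follows by applying elliptic regularity alternately to \eqref{ww4} and to \eqref{ww1}--\eqref{ww3}.
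\end{proof}

\begin{proposition}\label{Taylor}
Suppose that $\eta\in\XX^s_{3/4}$ for all $s$, and write $M=M(\bD)$ and $\bv=M(\eta\be_1)$. The quadratic and cubic parts of $\NN$ are
\begin{align*}
\NN_2(\eta)&=c^2\Big(\tfrac12\eta_x^2+\eta\eta_{xx}+\tfrac12|\bv|^2+\be_1\cdot M(\eta\bv)\Big),\\
\NN_3(\eta)&=\tfrac12\nabla\cdot(|\nabla\eta|^2\nabla\eta)-c^2\Big(\bv\cdot M(\eta\bv)+\be_1\cdot M\big(\eta M(\eta\bv)\big)\\
&\hspace{4.2cm}+\eta\bv\cdot\nabla\eta_x+\tfrac12\be_1\cdot M(\eta^2\nabla\eta_x)+\tfrac12\nabla\cdot(\eta^2\bv)_x\Big).
\end{align*}
\end{proposition}
\begin{proof}
It suffices to consider $\eta\in C_0^\infty(\R^2)$. Then $\EE$ is the $L^2$-gradient of
\[
\int\Big(\tfrac12\eta^2+\sqrt{1+|\nabla\eta|^2}-1\Big)-c^2\mathcal L(\eta),\qquad\mathcal L(\eta)=\frac12\int\eta_x\,G(\eta)^{-1}\eta_x,
\]
where $G(\eta)$ is the Dirichlet--Neumann operator. Its expansion $G_0+G_1+G_2+\cdots$ is given by
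\[
G_1=-\nabla\cdot\eta\nabla-G_0\eta G_0,\qquad G_2=\tfrac12\big(G_0\eta^2\Delta+\Delta\eta^2G_0\big)+G_0\eta G_0\eta G_0
\]
(Craig, Schanz \& Sulem 1997). Let $f=G_0^{-1}\eta_x$, so that $\bv=-\nabla f$ and $G_1f=\nabla\cdot(\eta\bv)-G_0(\eta\eta_x)$. The cubic and quartic parts of $\mathcal L$ are
\begin{align*}
-\frac12\int fG_1f&=\frac12\int\eta\big(\eta_x^2-|\bv|^2\big),\\
\frac12\int\big(G_1f\,G_0^{-1}G_1f-fG_2f\big)&=\frac12\int\big(\eta\bv\cdot M(\eta\bv)+\eta^2\bv\cdot\nabla\eta_x\big),
\end{align*}
and the result follows by taking gradients.
\end{proof}

For complex-valued $\zeta$ in a fixed bounded subset of $\YY^1$ we define
\[
\tilde\zeta=\tilde\kappa(\eps\bD)\zeta,\qquad\eta_1(\bx)=\eps\re\big(\e^{\ii\omega x}\tilde\zeta(\eps\bx)\big),
\]
so that $\|\tilde\zeta-\zeta\|_0\lesssim\eps$ and $|\eta_1|_{4,3/4}\lesssim\eps$. We then set $\eta=\eta_1+\eta_2$, where
\begin{equation}\label{eta2}
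\eta_2=-T(\bD)\NN(\eta_1+\eta_2).
\end{equation}
The right-hand side of \eqref{eta2} is $O(\Lambda^3|\eta|_{4,3/4}^2)$ in $\XX^4_{3/4}$, and its derivative is $O(\Lambda^3|\eta|_{4,3/4})$. The contraction mapping principle therefore determines $\eta_2$ as a boundedly analytic function of $\eta_1$ on the ball of radius $\Lambda^{-4}$. In the Taylor expansions of $\eta_2$, $V(\eta)$ and $\NN(\eta)$ in powers of $\eta_1$, the remainder of order $l$ is consequently $O((\Lambda^4\eps)^l)$.

Define $\CC(\zeta)\in\YY^0$ by
\[
\CC(\zeta)(\eps\bx)=-\eps^{-3}\tilde\kappa(\bD)\big(\e^{-\ii\omega x}\NN(\eta)\big)(\bx).
\]
Suppose that $\zeta$ solves the \emph{reduced equation}
\begin{equation}\label{reduced}
\zeta=J_\eps\big(\CC(\zeta)+Z\big)
\end{equation}
with a forcing term $Z\in\YY^0$. Then $\tilde\zeta=\zeta$, and applying $g(\bD)$ to $\eta_1$ and to \eqref{eta2} gives
\begin{equation}\label{pressure}
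\EE(\eta)=2\eps^3\re\big(\e^{\ii\omega x}(\kappa(\eps\bD)Z)(\eps\bx)\big).
\end{equation}
Our aim is thus to solve \eqref{reduced} with $Z=0$. The reflection $x\mapsto-x$ corresponds to $\zeta(X,Y)\mapsto\bar\zeta(-X,Y)$, and this map commutes with $\CC$ and $J_\eps$.

A term of degree $l\le4$ in $\eta_1$ has its spectrum within distance $l/10$ of the points $j\omega\be_1$, where $|j|\le l$ and $j\equiv l$ modulo $2$. It is therefore a sum of \emph{harmonics} $\e^{\ii j\omega x}f_j(\eps\bx)$, and we denote $f_0$ by $[\,\cdot\,]_0$. By Proposition~\ref{mult}(iii), a multiplier which is smooth near the spectrum of the $j$th harmonic acts boundedly on $f_j$ in each space $\YY^r_\alpha$. It can be \emph{frozen}, that is, replaced by its value at $j\omega\be_1$, with an error $O(\eps\|f_j\|_{1,\alpha})$ in $\YY^0_\alpha$. For $j\neq0$ the symbols $M$ and $T$ may moreover be replaced by those for $h=\infty$, $\omega=1$, $c^2=2$, with an error $O(\mu^2)$.

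\begin{lemma}\label{fields}
There is a complex vector $V_*\in\HH$ of size $O(1)$ such that
\begin{align*}
\eta_2&=-\eps^2\re(\e^{2\ii\omega x}\tilde\zeta^2)+O(\eps^2\nu)&&\text{in }\XX^4_{3/4},\\
V&=R(\bD)\eta_1-\tfrac12\eps^2R(\eps\bD)|\tilde\zeta|^2+\eps^2\re(\e^{2\ii\omega x}\tilde\zeta^2V_*)+O(\eps^2\nu)&&\text{in }\XX^3_{2/3}.
\end{align*}
\end{lemma}
\begin{proof}
The cubic remainders are $O(\eps^2\nu)$. The quadratic parts of $\eta_2$ and $V$ are
\[
\eta_{\rm q}=-T(\bD)\NN_2(\eta_1),\qquad R(\bD)\eta_{\rm q}-P(\bD)\big(B_1(\eta_1)R(\bD)\eta_1\big),
\]
where $B_1$ is the linear part of $B$. Their second harmonics are found by freezing, which amounts to computing with $\eta_1=\cos x$. In that case $\bv=\cos x\,\be_1$, $\NN_2=\cos2x$ and $g(2\be_1)=1$, so that $\eta_{\rm q}=-\cos2x$.

We turn to the zeroth harmonics. With $\bv_1=M(\eta_1\be_1)$ we have
\[
[\NN_2(\eta_1)]_0=c^2\big(f+\be_1\cdot M(\eps\bD)[\eta_1\bv_1]_0\big),\qquad f=\big[\tfrac12\eta_{1x}^2+\eta_1\eta_{1xx}+\tfrac12|\bv_1|^2\big]_0 .
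\]
Here $[\eta_1\bv_1]_0=O(\eps^2)$ in $\YY^1_{3/2}$, and freezing shows that
\[
f=\tfrac14\eps^2\omega^2(\coth^2\omega h-1)|\tilde\zeta|^2+O(\eps^3)\quad\text{in }\YY^0_{3/2}.
\]
Let $m$ be any symbol with $m\prec1$ for $|\bk|\le1$. Apply Proposition~\ref{mult}(ii) to $mTM$ acting on $[\eta_1\bv_1]_0$ and to $mT$ acting on the first term of $f$, and Proposition~\ref{mult}(i) to the remainder in $f$. The result is
\begin{equation}\label{zeroth}
\|m(\eps\bD)[\eta_{\rm q}]_0\|_{0,7/8}\lesssim\eps^2(\mu L+h^{-2}+\eps\Lambda)\lesssim\eps^2\nu .
\end{equation}
Taking $m=1$ proves the first formula, and taking $m=R$ disposes of $[R(\bD)\eta_{\rm q}]_0$.

Let
\begin{equation}\label{q}
q(z)=\frac{\sinh\omega(z+h)}{\sinh\omega h}\qquad(q=\e^{\omega z}\text{ if }h=\infty).
\end{equation}
By \eqref{R} the frozen value of $R(\bD)\eta_1$ is $(q'\eta_1,0,-q\eta_{1x})$. Hence
\[
B_1(\eta_1)R(\bD)\eta_1=\big(\chi'q'\eta_1^2+\chi q\eta_{1x}^2,\ 0,\ (\chi'q-\chi q')\eta_1\eta_{1x}\big)+O(\eps^3).
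\]
Since $q''=\omega^2q$, its zeroth harmonic is $(b'u,0,-bu_x)+O(\eps^3)$, where $b=\frac12\chi q'$ and $u=\eps^2|\tilde\zeta(\eps\bx)|^2$; note that $u_x=O(\eps^3)$. The second formula now follows from \eqref{trace}, Proposition~\ref{mult} and the fact that $b(0)=\frac12+O(h^{-2})$.
\end{proof}

\begin{lemma}\label{cubic}
\begin{enumerate}
\item[(i)] On bounded subsets of $\YY^1$, the map $\zeta\mapsto\CC(\zeta)-\gamma|\zeta|^2\zeta\in\YY^0$ has size $O(\nu)$ and Lipschitz constant $O(\nu)$.
\item[(ii)] There are vectors $\mathbf b_1,\mathbf b_2\in\R^2$ such that, on bounded subsets of $\YY^2$,
\[
\CC(\zeta)=\gamma|\zeta|^2\zeta+\zeta M_{11}(\eps\bD)|\zeta|^2+\ii\eps\big(|\zeta|^2\mathbf b_1\cdot\nabla\zeta+\zeta^2\mathbf b_2\cdot\nabla\bar\zeta\big)+O(\nu^2)\quad\text{in }\YY^0.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The terms of degree two and four in $\NN(\eta)$ have no first harmonic, and the quintic remainder contributes $O(\Lambda^{20}\eps^2)=O(\nu^2)$ to $\CC$. It remains to consider the first harmonic of
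\begin{equation}\label{third order}
\NN_3(\eta_1)+c^2\Big(\eta_{1x}\eta_{{\rm q}x}+(\eta_1\eta_{{\rm q}xx}+\eta_{\rm q}\eta_{1xx})+\bv_1\cdot\bv_{\rm q}+\be_1\cdot M(\eta_1\bv_{\rm q}+\eta_{\rm q}\bv_1)\Big),
\end{equation}
where $\bv_{\rm q}=M(\eta_{\rm q}\be_1)$.

(i) The terms containing $[\eta_{\rm q}]_0$, $[\bv_{\rm q}]_0$ or $[M(\eta_1\bv_1)]_0$ are $O(\eps^3\nu)$, by \eqref{zeroth} and Proposition~\ref{mult}(ii). In the others every multiplier can be frozen, so we compute with $\eta_1=\cos x$, $\eta_{\rm q}=-\cos2x$ and $c^2=2$. Term by term, the coefficient of $\cos x$ in \eqref{third order} is
\[
-\tfrac38-2\big(\tfrac12+\tfrac12-\tfrac34-\tfrac38-\tfrac38\big)-2\big(1-\tfrac52+1+\tfrac32\big)=-\tfrac{11}8=-2\gamma .
\]
This proves the bound $O(\nu)$. The argument is unchanged if $\bar\zeta$ is replaced by an independent function, and $\CC$ is holomorphic in the resulting pair of variables. The Lipschitz bound thus follows from Cauchy's estimate.

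(ii) In the terms which were frozen we now use Proposition~\ref{mult}(iii) with $r=2$. The correction is a linear combination of the components of $\eps|\zeta|^2\bD\zeta$ and $\eps\zeta^2\bD\bar\zeta$. Its coefficients are real, because $M$ and $T$ have real symbols and each term in Proposition~\ref{Taylor} contains an even number of derivatives.

Next, $[\eta_1\bv_1]_0=\frac12\eps^2|\zeta|^2\be_1+O(\eps^2\mu)$ in $\YY^1_{3/2}$, and $[M(\eta_1\bv_1)]_0=O(\eps^2\nu)$ in $\YY^1$. The two terms of $\NN_3$ which contain the latter function therefore sum to
\[
-2\eps^2\eta_1M_{11}(\eps\bD)|\tilde\zeta|^2+O(\eps^3\nu^2).
\]
Here $\tilde\zeta$ may be replaced by $\zeta$. Indeed, $|\tilde\zeta|^2-|\zeta|^2$ is $O(\eps)$ in $\YY^1_{3/2}$ and $O(1)$ in $\YY^2_{3/2}$, and the dyadic pieces of $M_{11}(\eps\bD)$ with $|\bK|\approx r\gtrsim\eps^{-1}$ have norm $O(\eps/r)$ from $\YY^2$ to $\YY^0$. This gives the second term in the formula.

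Finally, the proof of \eqref{zeroth} now applies also to first derivatives, so that $\|[\eta_{\rm q}]_0\|_{1,7/8}\lesssim\eps^2\nu$. Hence $[\bv_{\rm q}]_0$ and the $x$-derivatives of $[\eta_{\rm q}]_0$ are $O(\eps^2\nu^2)$. The two remaining terms $[\eta_{\rm q}]_0\eta_{1xx}$ and $\be_1\cdot M([\eta_{\rm q}]_0\bv_1)$ cancel after freezing, with an error $O(\eps^3\nu\mu)$.
\end{proof}

\section{Solution of the reduced equation}\label{projected}

We label the points of $\Sigma$ as $\bX_a$ and attach to each a number $s_a$ of modulus one. For the spine point in row $j$ we take $s_a=(-1)^j$. For the ribs $(0,Y_j)+r_j\bp_\pm(\xi_j)$ we take $s_a=(-1)^j\e^{\pm\ii\theta_j}$, where $|\theta_j|\le L^{-1}$. Let $\langle f_1,f_2\rangle=\re\int f_1\bar f_2\dd\bX$, and fix a smooth radial function $\vartheta\ge0$ which equals $1$ on $B_1(\mathbf0)$ and is supported in $B_2(\mathbf0)$. Define
\[
U_a=s_aQ(\cdot-\bX_a),\qquad U=\sum_aU_a,\qquad\Psi_a^m=s_aQ_m(\cdot-\bX_a),\qquad Z_a^m=\frac{\vartheta(\cdot-\bX_a)\Psi_a^m}{\langle\vartheta Q_m,Q_m\rangle}
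\]
for $m=1,2,3$, so that $\langle Z_a^m,\Psi_a^{m'}\rangle=\delta_{mm'}$. For real numbers $\lambda_a^m$ we write $Z_\lambda=\sum\lambda_a^mZ_a^m$ and $|\lambda|=\max|\lambda_a^m|$.

Distinct points of $\Sigma$ satisfy $|\bX_a-\bX_b|_*\ge L$. They satisfy $|\bX_a-\bX_b|_*\ge\frac75L$ unless they are consecutive spine points, or a rib and the spine point in its row. Since $\sum_a\e^{-|\bX-\bX_a|_*/10}\lesssim1$, we have
\begin{equation}\label{overlap}
\sum_a|\nabla^lU_a(\bX)|\lesssim\exp\Big(-\tfrac9{10}\min_a|\bX-\bX_a|_*\Big),\qquad\sum_{a\ne b}|\nabla^lU_a||\nabla^{l'}U_b|\lesssim\nu .
\end{equation}
In particular $U$ is bounded in each space $\YY^r$.

\begin{proposition}\label{linear}
For each $f\in\YY^1$ the problem
\[
\psi-A^{-1}\big(\gamma(2|U|^2\psi+U^2\bar\psi)+Z_\lambda\big)=f,\qquad\langle\psi,Z_a^m\rangle=0\ \text{ for all }a,m,
\]
has a unique solution $(\psi,\lambda)$ with $\psi\in\YY^1$, and $\|\psi\|_1+|\lambda|\lesssim\|f\|_1$.
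\end{proposition}
\begin{proof}
We first show that $\sup|\psi|+|\lambda|\lesssim\sup|f|$. Otherwise there is a sequence of such problems with $L\to\infty$, $\sup|\psi|+|\lambda|=1$ and $\sup|f|\to0$. Choose any index $a$ in each of them. The functions $\psi-f$ are bounded in $C^1$, so along a subsequence $\bar s_a\psi(\cdot+\bX_a)$ converges locally uniformly to a bounded function $\psi_\infty$, and $\lambda_a^m\to\lambda^m_\infty$. The limits satisfy
\[
A\psi_\infty-\gamma Q^2(2\psi_\infty+\bar\psi_\infty)=\sum_m\frac{\lambda_\infty^m\vartheta Q_m}{\langle\vartheta Q_m,Q_m\rangle},\qquad\langle\psi_\infty,\vartheta Q_m\rangle=0 .
\]
Testing with $Q_m$ gives $\lambda_\infty^m=0$. Then $A\psi_\infty\in L^2$, so that $\psi_\infty\in H^2$, and $\psi_\infty=0$ by Lemma~\ref{ground state}(ii). As the indices were arbitrary, $|\lambda|\to0$ and $\sup|U|^2|\psi|\to0$. The equation now gives $\sup|\psi|\to0$, which is a contradiction.

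The weighted estimate follows because $\gamma(2|U|^2\psi+U^2\bar\psi)+Z_\lambda$ is $O(\sup|\psi|+|\lambda|)$ in $\YY^0$. For a fixed configuration the problem is a compact perturbation of the identity, so uniqueness implies existence.
\end{proof}

\begin{lemma}\label{nonlinear}
There is a locally unique pair $(\psi,\lambda)$ with $\|\psi\|_1+|\lambda|\lesssim\nu$ and $\langle\psi,Z_a^m\rangle=0$ for all $a,m$, such that $\zeta=U+\psi$ solves \eqref{reduced} with $Z=Z_\lambda$. It depends continuously upon the parameters $d_j$, $r_j$, $\xi_j$, $\theta_j$. The corresponding function $\eta$ is even in $x$. Moreover $\lambda_a^1=\lambda_a^3=0$ at spine points, and the multipliers for the two ribs in a row agree up to sign.
\end{lemma}
\begin{proof}
Equation \eqref{reduced} is the problem in Proposition~\ref{linear} with
\begin{align*}
f={}&\gamma A^{-1}\Big(|U|^2U-\sum_a|U_a|^2U_a\Big)+\gamma A^{-1}\big(2U|\psi|^2+\bar U\psi^2+|\psi|^2\psi\big)\\
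&+A^{-1}\big(\CC(\zeta)-\gamma|\zeta|^2\zeta\big)+(J_\eps-A^{-1})\big(\CC(\zeta)+Z_\lambda\big).
\end{align*}
By \eqref{overlap}, Lemma~\ref{cubic}(i) and Proposition~\ref{inverse}, on bounded sets this expression is $O(\nu+\|\psi\|_1^2)$ in $\YY^1$, with Lipschitz constant $O(\nu+\|\psi\|_1)$. The contraction mapping principle applies on a ball of radius $O(\nu)$. It also yields continuity, since the weight $w$ may be kept fixed under small changes of the parameters. The last assertions follow from uniqueness, because $U$ is invariant under $\zeta\mapsto\bar\zeta(-X,Y)$.
\end{proof}

To evaluate the multipliers we introduce two interaction terms. The first is
\[
H(\bX)=\langle Q(\cdot-\bX),AQ\rangle=\gamma\int Q^3\,Q(\cdot-\bX).
\]
It depends only upon $r=|\bX|_*$, and we also write it as $H(r)$. By Lemma~\ref{ground state}(i) and dominated convergence there is a constant $c_2>0$ such that
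\begin{equation}\label{H}
H(r)\sim-H'(r)\sim c_2r^{-1/2}\e^{-r}\quad\text{as }r\to\infty .
\end{equation}
The second is
\[
\bF_{ab}=\frac12\int\nabla\rho_a\,M_{11}(\eps\bD)\rho_b\dd\bX,\qquad\rho_a=\vartheta\Big(\frac{\cdot-\bX_a}{\sqrt L}\Big)|U_a|^2 .
\]
Note that $\bF_{ab}=-\bF_{ba}$, and that $\rho=\sum_a\rho_a$ satisfies
\begin{equation}\label{rho}
\big\||U|^2-\rho\big\|_{2,7/8}\lesssim\e^{-\sqrt L}.
\end{equation}

\begin{lemma}\label{rib}
For the rib $\bX_a=(0,Y_j)+r_j\bp_+(\xi_j)$ one has
\begin{align*}
(\lambda_a^1,\lambda_a^2)&=\cos\theta_j\,\nabla H\big(r_j\bp_+(\xi_j)\big)-\sum_{b\ne a}\bF_{ab}+O(\mu L^{-6}),\\
\lambda_a^3&=\sin\theta_j\,H(r_j)+O(\mu L^{-6}).
\end{align*}
\end{lemma}
\begin{proof}
Write $\Psi=\Psi_a^m$ and $\Psi'=(J_\eps A-1)\Psi$. Proposition~\ref{inverse} gives $|\Psi'|\lesssim\mu(1+|\bX-\bX_a|)^{-10}$. Testing \eqref{reduced} with $A\Psi$ and using Lemmas~\ref{cubic}(i) and~\ref{nonlinear}, we obtain
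\begin{equation}\label{test}
\lambda_a^m=\langle A\zeta-\gamma|\zeta|^2\zeta,\Psi\rangle-\langle\CC(U)-\gamma|U|^2U,\Psi\rangle-\gamma\langle|U|^2U,\Psi'\rangle+O(\nu^2).
\end{equation}
Each $Q_m$ has a purely imaginary Fourier transform, and $J_\eps A$ has a real symbol. Hence
\begin{equation}\label{parity}
\langle s_af(\cdot-\bX_a),\Psi\rangle=\langle s_af(\cdot-\bX_a),\Psi'\rangle=0\quad\text{whenever }f(-\bX)=\bar f(\bX).
\end{equation}

In the third term of \eqref{test} we may replace $U$ by $U_a$ with an error $O(\mu L^{-8})$, since $U-U_a=O(\mu^{1/2})$ on $B_{L/4}(\bX_a)$. The term then vanishes by \eqref{parity}.

To the second term we apply Lemma~\ref{cubic}(ii). In the part containing $\mathbf b_1$ and $\mathbf b_2$ we may replace $U$ by $U_a$ with an error $O(\eps\nu)$, after which it vanishes by \eqref{parity}. Up to $O(\e^{-\sqrt L})$ in $L^1$, the function $\re(U\bar\Psi)$ equals $\frac12\partial_X\rho_a$, $\frac12\partial_Y\rho_a$ or $0$ for $m=1,2,3$. As in the proof of Lemma~\ref{cubic}(ii), the operator $M_{11}(\eps\bD)\colon\YY^2_{7/8}\to\YY^0$ has norm $O(\mu L)$. In view of \eqref{rho}, the mean-flow part is therefore the $m$th component of $(\sum_{b\neq a}\bF_{ab},0)$, with an error $O(\mu L\e^{-\sqrt L})$.

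For the first term we use the identity $A\Psi=\gamma(2|U_a|^2\Psi+U_a^2\bar\Psi)$. It shows that the terms linear in $\psi$ are $O(\nu^2)$, so that $\zeta$ may be replaced by $U$. Now $AU-\gamma|U|^2U$ is a sum of products of three packets whose indices are not all equal. If at most one index is $a$, then the product with $\Psi$ splits into two pairs with distinct indices, and all such terms together contribute $O(\nu^2)$. By the same identity the other terms contribute
\[
-\sum_{b\ne a}\langle U_b,A\Psi\rangle .
\]
We have $\langle U_b,AU_a\rangle=\re(s_a\bar s_b)H(\bX_a-\bX_b)$. Furthermore $(\Psi_a^1,\Psi_a^2)=-\nabla_{\bX_a}U_a$, and $\Psi_a^3$ is the derivative of $U_a$ with respect to $\arg s_a$. The spine point in row $j$ thus gives the stated terms, and the other points give $O(\mu^{6/5})$.
\end{proof}

\section{The momentum flux}\label{flux}

Let $\Theta=(I+B(\eta))V-F\eta$, and define
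\[
S(y)=\int_\R\Big(\ell-\eta_y\ell_{\eta_y}-c^2\int_{-h}^0\Theta_2V_2\dd z\Big)\dd x .
\]
The integrand is an analytic function of $(\eta,\nabla\eta,V)\in\R^3\times\HH$ which vanishes to second order at the origin. It is therefore $O(w^{-4/3})$, so that the integral converges and $S(y)\to0$ as $|y|\to\infty$. In this section $\|\cdot\|$ denotes the norm of $L^2(-h,0)$.

\begin{proposition}\label{conservation}
One has $S'(y)=\int_\R\EE(\eta)\eta_y\dd x$.
\end{proposition}
\begin{proof}
The functions $\nabla\eta$, $V$ and $\Theta$ are continuously differentiable in $\bx$. Since $P(\bD)V=V$ and $P(\bD)\Theta=0$, we have
\begin{equation}\label{curl}
\partial_yV_1=\partial_xV_2,\qquad\partial_zV_1=\partial_xV_3,\qquad\partial_zV_2=\partial_yV_3
\end{equation}
and $\int\Theta_3f'\dd z=\int(\partial_x\Theta_1+\partial_y\Theta_2)f\dd z$ for all $f\in H^1(-h,0)$. Taking $f=V_2(\bx)$ gives $(\Theta,V_y)_\HH=\nabla\cdot\int(\Theta_1,\Theta_2)V_2\dd z$. By the chain rule,
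\[
\partial_y\ell=\EE(\eta)\eta_y+\nabla\cdot\Big(\eta_y\ell_{\nabla\eta}+c^2\int_{-h}^0(\Theta_1,\Theta_2)V_2\dd z\Big),
\]
and we integrate this identity over strips $y_1<y<y_2$.
\end{proof}

The same calculation for the density $\frac12|V|_\HH^2-(Fu,V)_\HH$ shows that
\begin{equation}\label{linear flux}
\frac{\mathrm d}{\mathrm dy}\int_\R\Big(\tfrac12|V|_\HH^2-\|V_2\|^2-(Fu,V)_\HH\Big)\dd x=-\int_\R u_y\,M_{11}(\bD)u\dd x
\end{equation}
for $u\in C_0^\infty(\R^2)$ and $V=R(\bD)u$.

The individual terms in $S$ are much larger than $S$ itself. The next result exhibits the cancellation between them.

\begin{proposition}\label{squares}
With $q$ as in \eqref{q}, the part of $S$ which is quadratic in $(\eta,V)$ equals
\[
S_{\rm q}=\frac12\int_\R\Big(\eps^2(\eta^2+\eta_x^2)-\eta_y^2+c^2\big(\|V_1-q'\eta\|^2+\|V_3+q\eta_x\|^2-\|V_2\|^2\big)\Big)\dd x .
\]
\end{proposition}
\begin{proof}
The quadratic part of the integrand is
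\[
\tfrac12(\eta^2+\eta_x^2-\eta_y^2)+c^2\big(\tfrac12|V|_\HH^2-\|V_2\|^2-(F\eta,V)_\HH\big).
\]
The function $b=\chi-q$ belongs to $H_0^1(-h,0)$, so by \eqref{curl}
\[
\int_{-h}^0(b'\eta V_1-b\eta_xV_3)\dd z=-\partial_x\int_{-h}^0b\eta V_3\dd z .
\]
We may thus replace $F\eta$ by $(q'\eta,0,-q\eta_x)$. The result follows by completing the square, provided that $c_0^2\|q\|^2=c_0^2\|q'\|^2=1$. To verify this, let $f(k)=k\coth hk$. Direct calculation gives $f(\omega)=\|q'\|^2+\omega^2\|q\|^2$ and $f'(\omega)=2\omega\|q\|^2$. On the other hand $c_0^2f(\omega)=1+\omega^2$ and $c_0^2f'(\omega)=2\omega$, by the definition of $c_0$ and $\omega$.
\end{proof}

For $1\le j<N$ let $Y_j^*=\frac12(Y_j+Y_{j+1})$. We write $\sum^{(j)}$ for the sum over all pairs $(a,b)$ such that $\bX_a$ lies in one of the rows $1,\dots,j$ and $\bX_b$ lies in one of the rows $j+1,\dots,N$.

\begin{lemma}\label{flux lemma}
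For the solution in Lemma~\ref{nonlinear}, the quantity $S_j=\eps^{-3}S(Y_j^*/\eps)$ satisfies
\[
S_j=H'(d_j)+{\sum}^{(j)}\bF_{ba}\cdot\be_2+O(\mu L^{-6}).
\]
\end{lemma}
\begin{proof}
The line $Y=Y_j^*$ is at distance at least $0.48L$ from $\Sigma$, and $w\gtrsim1+|X|$ on it. In this proof we say that a function on the line is $O_*(b)$ if it is $O(b(1+\eps|x|)^{-2/3})$. The $x$-integral of $O_*(b)O_*(b')$ is $O(\eps^{-1}bb')$. By \eqref{overlap}, $\zeta$, $U$ and all derivatives of $U$ are $O_*(\mu^{2/5})$. Lemma~\ref{fields} and Proposition~\ref{mult} give
\[
(\eta,\nabla\eta,V)=\underbrace{(\eta_1,\nabla\eta_1,R(\bD)\eta_1)}_{O_*(\eps\mu^{2/5})}+\underbrace{\big(0,\mathbf0,-\tfrac12\eps^2R(\eps\bD)|\zeta|^2\big)}_{O_*(\eps^2\mu^{1/2})}+O_*(\eps^2\mu^{4/5}).
\]
We call the first two terms the carrier and the mean flow.

\emph{Higher-order terms.} The term of the integrand which is cubic in the carrier has zero integral, since its spectrum in $x$ avoids the origin. All other terms of degree three or more contribute $O(\eps^3\mu^{6/5})$ to $S$. It thus suffices to evaluate $S_{\rm q}$.

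\emph{The carrier.} Let $\dot q$ be the derivative of \eqref{q} with respect to $\omega$. By \eqref{R}, at $\bk=\omega\be_1$ we have
\[
R=(q',0,-\ii\omega q),\qquad\partial_{k_1}R=(\dot q',0,-\ii q-\ii\omega\dot q),\qquad\partial_{k_2}R=(0,q'/\omega,0).
\]
Apply Proposition~\ref{mult}(iii) to $U$ with $r=2$ and to $\psi$ with $r=1$. Up to errors $O_*(\eps^2\nu)$, the carrier satisfies
\begin{align*}
\eps\eta&=\eps^2\re(\e^{\ii\omega x}U),&V_1-q'\eta&=\eps^2\dot q'\im(\e^{\ii\omega x}U_X),\\
\eps\eta_x&=-\eps^2\omega\im(\e^{\ii\omega x}U),&V_3+q\eta_x&=-\eps^2\omega\dot q\re(\e^{\ii\omega x}U_X),\\
\eta_y&=\eps^2\re(\e^{\ii\omega x}U_Y),&V_2&=\eps^2\omega^{-1}q'\im(\e^{\ii\omega x}U_Y).
\end{align*}
These six quantities are $O_*(\eps^2\mu^{2/5})$, so all the error terms contribute $O(\eps^3\mu^{6/5})$ to $S_{\rm q}$. The cross terms between the carrier and the mean flow vanish, because their spectra in $x$ are disjoint.

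Up to $O(h^{-2})$ we have $\|q'\|^2=\frac12$ and $\|\dot q\|^2=\|\dot q'\|^2=\frac14$. The terms containing $\e^{\pm2\ii\omega x}$ gain a factor $\eps$ on integration by parts. The carrier therefore contributes
\[
\frac12\int_{Y=Y_j^*}\Big(|U|^2+\tfrac12|U_X|^2-|U_Y|^2\Big)\dd X=\re\int_{Y<Y_j^*}\bar U_Y\,AU\dd\bX
\]
to $S_j$, with an error $O(\mu^{6/5})$. Write $U=U^-+U^+$, where $U^-$ is the sum over the rows $1,\dots,j$. Since $AU_a=\gamma|U_a|^2U_a$, the restriction of $AU$ to $Y<Y_j^*$ differs from $AU^-$ by $O(\mu^{6/5})$ in $L^1$. As $\langle U^-_Y,AU^-\rangle=0$, the last integral equals
\[
\langle U^+_Y,AU^-\rangle+O(\mu^{6/5})=-{\sum}^{(j)}\re(s_a\bar s_b)\,\partial_YH(\bX_b-\bX_a)+O(\mu^{6/5})=H'(d_j)+O(\mu^{6/5}).
\]

\emph{The mean flow.} By \eqref{rho} and Proposition~\ref{mult}(ii) we may replace $|\zeta|^2$ by $\rho$, at the cost of an error $O(\mu\e^{-\sqrt L})$ in $S_j$. The function $\rho$ is compactly supported and vanishes near the line. Integrating \eqref{linear flux} with $u=-\frac12\eps^2\rho(\eps\bx)$, we find that the mean flow contributes
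\[
-\frac{c^2}4\int_{Y<Y_j^*}\rho_Y\,M_{11}(\eps\bD)\rho\dd\bX=\frac{c^2}2{\sum}^{(j)}\bF_{ba}\cdot\be_2
\]
to $S_j$; the pairs on the same side of the line cancel by antisymmetry. This contribution is $O(\mu)$, because the mean flow is $O_*(\eps^2\mu^{1/2})$. Since $c^2=2+O(\mu^2)$, the result follows.
\end{proof}

\begin{lemma}\label{vanish}
If the multipliers for all ribs vanish and $S_1=\dots=S_{N-1}=0$, then $\lambda=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{nonlinear} the only remaining multipliers are the numbers $\lambda_a^2$ at spine points. Choose $a$ with $|\lambda_a^2|=|\lambda|$. The lines $Y=Y_j^*$ divide the plane into strips and two half-planes; let $\mathcal O$ be the one which contains $\bX_a$. Proposition~\ref{conservation} shows that
\[
\int_{\eps\bx\in\mathcal O}\EE(\eta)\eta_y\dd\bx=0 .
\]
Here $\EE(\eta)$ is given by \eqref{pressure}, and $\eta_y=\eps^2(\re(\e^{\ii\omega x}U_Y)+O(\nu))$ by Lemma~\ref{fields}. Moreover
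\[
|\kappa(\eps\bD)Z_b^2-Z_b^2|\lesssim\eps(1+|\bX-\bX_b|)^{-4},\qquad\sum_b\int_{\mathcal O}(1+|\bX-\bX_b|)^{-4}\dd\bX\lesssim1,
\]
and $U_Y=\Psi_a^2+O(\nu)$ on the support of $Z_a^2$. The integral therefore equals $\eps^3(\lambda_a^2+O(\nu|\lambda|))$, so that $\lambda=0$.
\end{proof}

\section{Balancing the forces}\label{balance}

We begin by computing $\bF_{ab}$. Let
\[
t=\frac{\eps h}L,\qquad\tau=\frac\eps{L^4}+\frac1{hL^3},\qquad\text{so that}\quad\mu L^{-4}\le\tau\le\mu L^{-3},
\]
and for $\bX\ne\mathbf0$ define
\[
W_t(\bX)=\int_\R\partial_X^2\big(|\bX|^2+s^2\big)^{-1/2}\dd m_t(s),\qquad m_t=\frac t{2\pi(1+t)}\sum_{l\in\mathbb Z}\delta_{2lt}.
\]
With $m_0=\mathrm ds/4\pi$ and $m_\infty=\delta_0/2\pi$, the function $W_t$ depends continuously upon $t\in[0,\infty]$ in $C^\infty_{\rm loc}(\R^2\setminus\{\mathbf0\})$. It satisfies $|\nabla^lW_t(\bX)|\lesssim|\bX|^{-2-l}$ for $|\bX|\ge\frac12$, uniformly in $t$.

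We have $1/G_0(\bk)=|\bk|^{-1}\sum_l\e^{-2|l|h|\bk|}$, and the multiplier $|\bk|^{-1}\e^{-s|\bk|}$ has the kernel $\frac1{2\pi}(|\bx|^2+s^2)^{-1/2}$. Away from the origin the kernel of $M_{11}(\eps\bD)$ is therefore $-L\tau W_t(\bX/L)$. Since $\rho_a$ is supported within distance $2\sqrt L$ of $\bX_a$, it follows that
\begin{equation}\label{F}
\bF_{ab}=c_3\tau\Big(\nabla W_t(\bp_{ab})+O\big(L^{-1/2}|\bp_{ab}|^{-3}\big)\Big),\qquad\bp_{ab}=\frac{\bX_a-\bX_b}L,
\end{equation}
for $a\neq b$, where $c_3=\frac12(\int Q^2)^2$. The effect on a rib of an infinite, equally spaced spine and of its own mirror image is described by
\[
\Omega_t(\bX)=\sum_{l\in\mathbb Z}W_t(\bX-l\be_2)+\tfrac12W_t(2X,0),\quad X>0,\qquad u_t(\xi)=\Omega_t(\bp_+(\xi)).
\]

\begin{proposition}\label{signs}
There exist $\delta\in(0,\frac1{100}]$ and $c_*>0$ such that the following statements hold for all $t\in[0,\infty]$.
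\begin{enumerate}
\item[(i)] One has $\partial_YW_t\ge0$ in the cone $2|X|\le Y$. Furthermore $\partial_YW_t(\be_2)\ge c_*$ and
\[
\partial_YW_t(\be_2)+2\,\partial_YW_t(\be_2+\bp_\pm(\xi))\ge c_*\quad\text{for }|\xi|\le\delta .
\]
\item[(ii)] One has $\partial_X\Omega_t(\bp_+(\xi))\le-c_*$ for $|\xi|\le\delta$.
\item[(iii)] The function $u_t'$ is odd, and $|u_t'(\delta_t)|\ge c_*$ for some $\delta_t\in(0,\delta]$.
\end{enumerate}
\end{proposition}
\begin{proof}
By compactness of $[0,\infty]$, for the bounds in (i) and (ii) it suffices to prove strict inequalities for each $t$ at $\xi=0$.

(i) The integrand in $\partial_YW_t$ is $3Y(Y^2+s^2-4X^2)(|\bX|^2+s^2)^{-7/2}$. It is nonnegative in the cone and positive at $\be_2$. The last inequality holds because
\[
(1+s^2)^{-5/2}+2(s^2-1)(\tfrac32+s^2)^{-7/2}>0 .
\]
This is obvious for $|s|\ge1$. For $|s|<1$ the modulus of the ratio of the second term to the first is at most $\frac43(\frac45)^{5/2}<1$.

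(ii) Let $\hat m_t=(1+t)^{-1}\sum_l\delta_{l\pi/t}$, with $\hat m_0=\delta_0$ and $\hat m_\infty=\mathrm dK_3/\pi$, and write $K=(K_2^2+K_3^2)^{1/2}$. The kernel formula above, now used in the variables $(Y,s)$, and Poisson summation give
\begin{align*}
W_t(\bX)&=\frac1{4\pi}\iint K\e^{-KX+\ii K_2Y}\dd K_2\dd\hat m_t(K_3),\\
\sum_lW_t(\bX-l\be_2)&=\frac12\sum_{K_2\in2\pi\mathbb Z}\int K\e^{-KX+\ii K_2Y}\dd\hat m_t(K_3)
\end{align*}
for $X>0$. Both functions have a negative $X$-derivative on $Y=0$.

(iii) Fix $\delta$ so that (i) and (ii) hold. The last two formulas show that $u_t$ is even and real analytic on $(-1,1)$. As $\xi\uparrow1$ we have $\bp_+(\xi)-\be_2=(X,O(X^2))$ with $X\downarrow0$. The two singular terms in $\Omega_t$ then tend to $+\infty$, since the singular part of $W_t$ is a positive multiple of $\partial_X^2|\bX|^{-1}$ for $t>0$ and of $-\partial_X^2\log|\bX|$ for $t=0$. Hence $u_t$ is not constant, and $\max_{[0,\delta]}|u_t'|>0$ by analyticity. This maximum is continuous in $t$, and so has a positive lower bound.
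\end{proof}

The Poincar\'e--Miranda theorem (Miranda 1940) states that a continuous map from a box in $\R^l$ to $\R^l$ has a zero if, for each $i$, its $i$th component is positive on one of the two faces normal to the $i$th axis and negative on the other.

\begin{proof}[Proof of Theorem~\ref{main}]
We apply this result to the box
\[
d_j,\ r_j\in[L,L+4\log L],\qquad|\xi_j|\le\delta_t,\qquad|\theta_j|\le L^{-1}.
\]
With $d_j$ we associate the function $S_j$. With $r_j$, $\xi_j$ and $\theta_j$ we associate respectively
\[
\lambda_a^1,\qquad(\lambda_a^1,\lambda_a^2)\cdot\bp_+'(\xi_j),\qquad\lambda_a^3,
\]
where $a$ is the rib in Lemma~\ref{rib}. These functions are continuous by Lemma~\ref{nonlinear}. Below, $o(1)$ denotes a quantity which tends to zero as $\mu\to0$ for fixed $N_0$, uniformly over all words and all points of the box.

We first estimate the mean-flow terms. At most $9l$ of the pairs in $\sum^{(j)}$ are $l$ rows apart, so that $\sum^{(j)}|\bp_{ab}|^{-3}\lesssim1$. The pairs containing a rib in a row $j'$ with $|j'-j-\frac12|\ge\frac12N_0$ contribute $O(N_0^{-2})$ to this sum, and at most one ribbed row remains. For every remaining pair, $\bp_{ba}$ lies in the cone $2|X|\le Y$ unless the pair consists of a rib and a spine point in the rows $j$ and $j+1$. There are either two such exceptional pairs or none, and we group them with the pair of spine points in these two rows. Equation \eqref{F} and Proposition~\ref{signs}(i) give
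\begin{equation}\label{spine sum}
c_3\tau\big(c_*-O(N_0^{-2})-o(1)\big)\le{\sum}^{(j)}\bF_{ba}\cdot\be_2\lesssim\tau .
\end{equation}
A ribbed row has at least $N_0-1$ unribbed rows on each side, and $d_j/L$ and $r_j/L$ are $1+o(1)$. For the rib $a$ we thus have
\begin{equation}\label{rib sum}
\sum_{b\ne a}\bF_{ab}=c_3\tau\big(\nabla\Omega_t(\bp_+(\xi_j))+O(N_0^{-2})+o(1)\big).
\end{equation}
We fix $N_0$ so large that the terms $O(N_0^{-2})$ are smaller than $\frac14c_*$, and then take $\mu$ small. The errors $O(\mu L^{-6})$ in Lemmas~\ref{rib} and~\ref{flux lemma} are $o(\tau)$. By \eqref{H},
\[
-H'(L)\gtrsim\mu L^{-1/2}\gg\tau,\qquad-H'(L+4\log L)\lesssim\mu L^{-9/2}=o(\tau).
\]
The signs on the faces of the box are now as follows.
\begin{itemize}
\item By Lemma~\ref{flux lemma} and \eqref{spine sum}, $S_j$ is negative for $d_j=L$ and positive for $d_j=L+4\log L$.
\item By Lemma~\ref{rib}, \eqref{rib sum} and Proposition~\ref{signs}(ii), $\lambda_a^1$ is negative for $r_j=L$ and positive for $r_j=L+4\log L$.
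\item Since $H(r_j\bp_+(\xi))$ does not depend upon $\xi$,
\[
(\lambda_a^1,\lambda_a^2)\cdot\bp_+'(\xi_j)=-c_3\tau\big(u_t'(\xi_j)+O(N_0^{-2})+o(1)\big).
\]
This has opposite signs for $\xi_j=\pm\delta_t$, by Proposition~\ref{signs}(iii).
\item For $\theta_j=\pm L^{-1}$ we have $|\sin\theta_j|H(r_j)\gtrsim\mu L^{-11/2}$, so that $\lambda_a^3$ has the sign of $\theta_j$.
\end{itemize}

There is therefore a point of the box at which all these functions vanish. The second component of $\bp_+'$ is $1$, so the multipliers for all ribs vanish there. Lemma~\ref{vanish} gives $\lambda=0$, and $\EE(\eta)=0$ by \eqref{pressure}. Lemmas~\ref{fields} and~\ref{nonlinear} show that
\[
\eta=\eps\re\big(\e^{\ii\omega x}U(\eps\bx)\big)+O(\eps\nu)
\]
uniformly, which implies \eqref{shape} because $|\theta_j|\le L^{-1}$. Finally, $\eta$ is the profile of a fully localised solitary wave by Lemma~\ref{analytic}. None of the smallness conditions on $\mu$ involves $\sigma$.
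\end{proof}

\begin{proof}[Proof of Corollary~\ref{count}]
(i) By \eqref{shape}, the set $\{\bX:|\eta_\sigma(\bX/\eps)|\ge\frac12\eps Q(\mathbf0)\}$ lies within Hausdorff distance $O(1)$ of $\Sigma$. Since $L$ is large, the profile determines which rows are ribbed. Translations and the reflection in $x$ do not change this pattern, and the reflection in $y$ reverses it. The words of length $n$ thus give at least $2^{n-1}$ geometrically distinct waves. By Lemma~\ref{analytic} their energies are at most $C(\eps)(n+1)N_0$.

(ii) Apply Theorem~\ref{main} to the words $(\sigma_{1-2l},\dots,\sigma_{2l})$, $l\in\mathbb N$. Shift the row index by the even number $2lN_0$, and translate so that $Y_0=0$. As $l\to\infty$, each of the parameters in \eqref{box} converges along a diagonal subsequence. The bounds for $\eta$ in $\XX^4_{3/4}$ and $V$ in $\XX^3_{2/3}$ are independent of $l$. By the local elliptic estimates in the proof of Lemma~\ref{analytic}, a further subsequence of $(\eta,\nabla_3\Phi)$ converges locally with all derivatives. The limit solves \eqref{ww1}--\eqref{ww4} and satisfies \eqref{shape}. It also satisfies $|\eta|\lesssim\eps(\eps|x|-L)^{-3/4}$ for $\eps|x|>L$.
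\end{proof}

\section*{References}
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=1pt \parsep=0pt}
\small
\item T. R. Akylas, F. Dias \& R. H. J. Grimshaw (1998). The effect of the induced mean flow on solitary waves in deep water. \emph{J. Fluid Mech.} 355, 317--328.
\item B. Buffoni \& M. D. Groves (1999). A multiplicity result for solitary gravity-capillary waves in deep water via critical-point theory. \emph{Arch. Rat. Mech. Anal.} 146, 183--220.
\item B. Buffoni, M. D. Groves, S.-M. Sun \& E. Wahl\'en (2013). Existence and conditional energetic stability of three-dimensional fully localised solitary gravity-capillary water waves. \emph{J. Diff. Eqns.} 254, 1006--1096.
\item B. Buffoni, M. D. Groves \& J. F. Toland (1996). A plethora of solitary gravity-capillary water waves with nearly critical Bond and Froude numbers. \emph{Phil. Trans. Roy. Soc. Lond. A} 354, 575--607.
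\item B. Buffoni, M. D. Groves \& E. Wahl\'en (2018). A variational reduction and the existence of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface tension. \emph{Arch. Rat. Mech. Anal.} 228, 773--820.
\item B. Buffoni, M. D. Groves \& E. Wahl\'en (2022). Fully localised three-dimensional gravity-capillary solitary waves on water of infinite depth. \emph{J. Math. Fluid Mech.} 24, 55.
\item W. Craig, U. Schanz \& C. Sulem (1997). The modulational regime of three-dimensional water waves and the Davey--Stewartson system. \emph{Ann. Inst. Henri Poincar\'e Anal. Non Lin\'eaire} 14, 615--667.
\item K. B. Dysthe (1979). Note on a modification to the nonlinear Schr\"odinger equation for application to deep water waves. \emph{Proc. Roy. Soc. Lond. A} 369, 105--114.
\item M. Ehrnstr\"om \& M. D. Groves (2026). A plethora of fully localised solitary waves for the full-dispersion Kadomtsev--Petviashvili equation. \emph{J. Nonlinear Waves} 2, 1--19; arXiv:2512.15487.
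\item B. Gidas, W.-M. Ni \& L. Nirenberg (1981). Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$. \emph{Adv. Math. Suppl. Stud.} 7A, 369--402.
\item M. D. Groves \& S.-M. Sun (2008). Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem. \emph{Arch. Rat. Mech. Anal.} 188, 1--91.
\item M. D. Groves \& E. Wahl\'en (2025). Fully localised three-dimensional solitary water waves on Beltrami flows with strong surface tension. arXiv:2511.16843.
\item C. Gui, S. Lai, Y. Liu, J. Wei \& W. Yang (2025). From KP-I lump solution to travelling wave of 3D gravity-capillary water wave problem. arXiv:2509.06084.
\item S. J. Hogan (1985). The fourth-order evolution equation for deep-water gravity-capillary waves. \emph{Proc. Roy. Soc. Lond. A} 402, 359--372.
\item N. Kapouleas (1990). Complete constant mean curvature surfaces in Euclidean three-space. \emph{Ann. Math.} 131, 239--330.
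\item M. K. Kwong (1989). Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$. \emph{Arch. Rat. Mech. Anal.} 105, 243--266.
\item F.-H. Lin, W.-M. Ni \& J. Wei (2007). On the number of interior peak solutions for a singularly perturbed Neumann problem. \emph{Comm. Pure Appl. Math.} 60, 252--281.
\item E. Lokharu \& D. Nilsson (2026). Nonexistence of fully localized three-dimensional solitary gravity waves. arXiv:2612.05401.
\item J. C. Luke (1967). A variational principle for a fluid with a free surface. \emph{J. Fluid Mech.} 27, 395--397.
\item C. Miranda (1940). Un'osservazione su un teorema di Brouwer. \emph{Boll. Un. Mat. Ital.} (2) 3, 5--7.
\item M. Musso, F. Pacard \& J. Wei (2012). Finite-energy sign-changing solutions with dihedral symmetry for the stationary nonlinear Schr\"odinger equation. \emph{J. Eur. Math. Soc.} 14, 1923--1953.
\item D. Ruiz \& G. Vaira (2011). Cluster solutions for the Schr\"odinger--Poisson--Slater problem around a local minimum of the potential. \emph{Rev. Mat. Iberoam.} 27, 253--271.
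\item Z. Wang \& J.-M. Vanden-Broeck (2015). Multilump symmetric and nonsymmetric gravity-capillary solitary waves in deep water. \emph{SIAM J. Appl. Math.} 75, 978--998.
\item M. I. Weinstein (1985). Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.} 16, 472--491.
\end{list}

\end{document}
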